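\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notations}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hp}{\hslash}
\newcommand{\pdb}{\bar{\partial}}
\newcommand{\half}{\tfrac12}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\Ver}{\mathsf{V}}
\newcommand{\KS}{\mathrm{KS}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Tropical counting from Kodaira-Spencer gravity]{Tropical counting in all genera\\ from Kodaira-Spencer gravity}
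\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a toric threefold and let $\check X=(\C^*)^3$ be the mirror of $X$ relative to its toric boundary. The Maurer-Cartan equation for polyvector fields on $\check X$ is the equation of motion of Kodaira-Spencer gravity, whose $g$-loop Feynman integrals were proposed by Bershadsky, Cecotti, Ooguri and Vafa as the genus $g$ B-model. We prove that these integrals converge without counterterms, and that in the tropical limit their sum is the genus $g$ Gromov-Witten invariant of $X$ relative to its boundary. This holds for every genus, arbitrary tangency conditions and incidence conditions given by subtori. Superabundant tropical curves are resolved by the heat kernel, and each resolution is counted with a Gaussian probability. Loops which shrink to a point turn the classical multiplicity $\mu$ of a vertex into $\frac{2}{\lambda}\sin\frac{\mu\lambda}{2}$.
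\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Kontsevich-Soibelman \cite{KS} and Fukaya \cite{Fukaya} proposed that curve counts should arise from the deformation theory of the mirror, by asymptotic analysis near a large complex structure limit. Chan-Leung-Ma \cite{CLM} obtained scattering diagrams in this way. Chan-Ma \cite{CM} then solved the Maurer-Cartan equation for polyvector fields on $(\C^*)^2$ by a sum over trees, and showed that the trees count the tropical disks of Gross' mirror theorem \cite{Gross}. Polyvector fields were also related to tropical multiplicities by Mandel-Ruddat \cite{MandelRuddat}, and to tropical tree amplitudes by Losev-Lysov \cite{LL}. A motivation stated in \cite{CM} was the higher genus B-model, which is the subject of this paper.

On a Calabi-Yau threefold, the Maurer-Cartan equation is the equation of motion of a cubic field theory, {\em Kodaira-Spencer (abbrev. KS) gravity}. Bershadsky-Cecotti-Ooguri-Vafa \cite{BCOV} predicted that its Feynman graphs with $g$ loops compute the genus $g$ Gromov-Witten (abbrev. GW) invariants of the mirror. Costello-Li \cite{CL} gave a mathematical framework for this theory in every dimension. In dimension one the prediction is a theorem of Li \cite{Li}; see also \cite{Dijkgraaf, BBBM}. In higher dimensions, the ultraviolet finiteness of holomorphic Feynman integrals is known \cite{BGKWY, Wang}, and quantizations have recently been constructed \cite{LiWang, Local}. These are existence results. To test the prediction in dimension three one has to evaluate the loop integrals.

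We do this for $\check X=(\C^*)^3$, the local model for the smooth part of a Strominger-Yau-Zaslow fibration. Its A-model is the GW theory of toric threefolds relative to their boundary. Parker \cite{Parker} computed this theory tropically, and it is a building block for degenerations of general threefolds; see also \cite{Bousseau, MR}.

Two phenomena occur here which are absent for plane curves \cite{Mikhalkin} and for rational curves \cite{NS}. {\em Superabundant} tropical curves, whose loops impose dependent conditions, cannot be avoided by moving the constraints. Moreover, each vertex of a tropical curve contributes in every genus. The KS action has a single vertex, of genus zero, so both phenomena have to come out of the analysis.

\subsection{Asymptotic behavior of Feynman integrals}

Let $M\cong\Z^3$ be the character lattice of $\check X$ and $N$ its dual. Let $m_1,\dots,m_n\in M$, with $n\geq3$, have sum zero and not all vanish. Choose saturated sublattices $M_i\ni m_i$ whose coranks add up to $n$. We write $N_g$ for the connected genus $g$ GW invariant which counts curves with contact order $m_i$ at the $i$-th marked point, this point being constrained to a translate of the subtorus given by $M_i$. A point with $m_i=0$ is an interior marked point.

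On the mirror, let $z=x+i\theta$ be the logarithmic coordinate. Fix a Euclidean metric on $N_\R$, which gives a flat K\"ahler metric on $\check X$ and identifies $N_\R$ with $M_\R$. For $a_i\in (M/M_i)_\R$ we take the inputs
\begin{equation}\label{eqn:input}
\Pi_i=\delta_i\, e^{m_i\cdot z}\,\nu_i .
\end{equation}
Here $\nu_i$ is the primitive polyvector conormal to $M_i$, and $\delta_i$ is a Gaussian Thom form of width $\hp^{-1/2}$ along $\hp^{-1}a_i+M_{i,\R}$. After rescaling $x$ by $\hp$, these are inputs of the kind used in \cite{CM}. Let
$$
\KS_g(\hp)=\sum_\Gamma \frac{1}{|\Aut\Gamma|}\int_{\R_{>0}^{E(\Gamma)}}\omega_\Gamma
$$
be the $g$-loop amplitude of KS gravity with these inputs. The sum is over connected trivalent graphs of genus $g$ with $n$ labelled legs, and $\omega_\Gamma$ is the Feynman integrand as a form in the heat times of the edges (see Definition \ref{def:feynman}).

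\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:main_intro}
Every $\omega_\Gamma$ is absolutely integrable. For every $g\geq0$, every metric and all $a_i$, we have
$$
\lim_{\hp\to0}\KS_g(\hp)=N_g .
$$
\end{theorem}

The input of \cite{CM} is a special case. Let $X$ be a smooth projective toric threefold with ray generators $m_\rho$ and Hori-Vafa potential $W=\sum_\rho q_\rho e^{m_\rho\cdot z}$. The genus $g$ free energy of a field is the sum over $n$ of $1/n!$ times the $g$-loop amplitude with $n$ copies of that field. By multilinearity we obtain:

\begin{corollary}
Suppose that $\sum d_\rho m_\rho=0$ and $\sum d_\rho=2s>0$. In the genus $g$ free energy of
$W+\sum_{j=1}^s u_j\,\delta_{P_j}\,\partial_1\wedge\partial_2\wedge\partial_3,$
the coefficient of $u_1\cdots u_s\prod q_\rho^{d_\rho}$ tends, as $\hp\to0$, to the genus $g$ relative invariant of curves through $s$ points which meet each toric divisor $D_\rho$ transversally in $d_\rho$ unlabelled points.
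\end{corollary}

\subsection{The quantum vertex from loop corrections}

Theorem \ref{thm:main_intro} follows from two statements about the B-model alone. A trivalent tropical type $(\Gamma,k)$ is a trivalent graph with balanced slopes $k_e\in M$ on its edges. Realizing it subject to the constraints is a square linear system with matrix $A_\Gamma(k)$. Let $\Ver(m_1,m_2,m_3)=1+O(\lambda^2)$ be the sum of all Feynman graphs with three legs, taken modulo translations and weighted by $\lambda^{2g}$. For a vertex $v$ we write $\Ver_v$ for its value on the slopes leaving $v$.

\begin{theorem}[=Theorem \ref{thm:limit}]\label{thm:limit_intro}
For generic $a_i$ we have, coefficient by coefficient,
$$
\lim_{\hp\to0}\sum_g\KS_g(\hp)\lambda^{2g-2+n}
=\sum_{\det A_\Gamma(k)\neq0}\frac{\Prob(\Gamma,k)\,|\det A_\Gamma(k)|}{|\Aut(\Gamma,k)|}\prod_v\lambda\Ver_v ,
$$
where $\Prob(\Gamma,k)\in[0,1]$ is the probability of Definition \ref{def:prob}.
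\end{theorem}

The probability is $1$ if the solution of the linear system has positive edge lengths, and $0$ if some length is negative. Intermediate values occur when some lengths vanish, so that $(\Gamma,k)$ resolves a superabundant curve. The heat kernel displaces an edge of length $\hp^{-1}$ by a random vector of size $\hp^{-1/2}$. This opens new edges of length $\hp^{-1/2}$, whose own displacements open edges of length $\hp^{-1/4}$, and so on. Then $\Prob(\Gamma,k)$ is the probability that every edge is opened with positive length.

\begin{theorem}[=Theorem \ref{thm:vertex}]\label{thm:vertex_intro}
If $m_1\wedge m_2$ is $\mu>0$ times a primitive bivector, then
$$
\Ver(m_1,m_2,m_3)=\frac{\sin(\mu\lambda/2)}{\mu\lambda/2}.
$$
Moreover $\Ver(m,-m,0)=1$ for $m\neq0$.
\end{theorem}

This is the vertex which Parker \cite{Parker} and Bousseau \cite{Bousseau} found in the A-model. The proof has three steps. First, the anomaly of the cubic theory vanishes at every loop order, because it is an invariant vector in a representation of $\Z/3$ which has no invariants. Hence $\Ver$ does not depend on the metric. Second, we enlarge two of the three circles of $\check X$, and find that the $g$-loop term is $c_g\mu^{2g}$ for a constant $c_g$. Third, a four-point relation determines all $c_g$ from the one-loop value $c_1=-\zeta(2)/4\pi^2=-1/24$.

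\subsection{Remarks}
\begin{enumerate}
\item
The only result from GW theory that we use is Parker's, recalled as Theorem \ref{thm:parker}. The relative invariants are understood in his sense.
\item
As in \cite{CM}, the inputs \eqref{eqn:input} are divergence-free to leading order in $\hp$. When $m_i\neq0$ they can be made exactly so, by taking the divergence of $\pm\delta_ie^{m_i\cdot z}\,n_i\wedge\nu_i$ with $m_i\cdot n_i=1$. By Proposition \ref{prop:long}(1), this does not change the limit.
\item
Our results concern primary insertions on the algebraic torus. We do not treat descendants or compact Calabi-Yau threefolds.
\end{enumerate}

\section{Tropical counting in dimension 3}\label{sec:counting}

We fix $(m_i,M_i,a_i)$ as in the introduction, and let $\pi_i:M\to M/M_i$ be the projection. We call $a=(a_i)$ {\em generic} if its $n$ coordinates in a lattice basis are linearly independent over $\Q$.

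\subsection{Graphs and flows}

\begin{notation}\label{not:graphs}
Graphs are finite and connected, with labelled legs. Legs are not counted as edges, and the $i$-th leg is attached at the vertex $v(i)$. A trivalent graph of genus $g$ with $n$ legs has $2g-2+n$ vertices and $3g-3+n$ edges. We orient each edge $e$ arbitrarily from $e_-$ to $e_+$, and write $x_e=x_{e_+}-x_{e_-}$.

For a set $S$ of edges, the {\em clusters} of $S$ are the components of the subgraph with edge set $S$ and all vertices. The legs of a cluster are its half-edges which do not belong to $S$. We write $g(S)$ for the sum of the genera of the clusters, and $\Gamma/S$ for the graph obtained by contracting them.

A {\em flow} assigns a vector $k_e$ to each edge so that, at each vertex, the incoming minus the outgoing vectors add up to the sum of the $m_i$ on its legs. Regard $t\in\R_{>0}^E$ as resistances and fix a vertex $v_0$. Let $c_{ev}(t)\in[-1,1]$ be the current through $e$ when a unit current enters at $v_0$ and leaves at $v$. The {\em electrical flow}
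$$k^*_e=\sum_i c_{e,v(i)}\,m_i$$
is the unique flow for which $t_ek^*_e$ sums to zero around every cycle.
\end{notation}

For $y\in M_\C^E$ we define linear maps on $M_\C^V\oplus\C^E$ by
$$
A^0_\Gamma(y)(x,t)=(x_e-t_ey_e)_{e\in E},\qquad
A_\Gamma(y)(x,t)=\big(A^0_\Gamma(y)(x,t),\,(\pi_ix_{v(i)})_i\big).
$$
If $\Gamma$ is trivalent then $A_\Gamma(y)$ is square. Determinants are taken in lattice bases, and cokernels are taken over $\Z$.

\begin{definition}
A {\em type} is a graph $\Gamma$ with an integral flow $k$. Let $Z_\Gamma$ be the real kernel of $A^0_\Gamma(k)$. A {\em tropical curve} is a point of $Z_\Gamma$ with all $t_e>0$. Let $ev:Z_\Gamma\to\bigoplus_i M_\R/\R m_i$ record the positions of the legs. A type is
\begin{itemize}
\item {\em general} if it contains a tropical curve, $\dim Z_\Gamma=n$ and $ev$ is injective;
\item {\em regular} if it is trivalent, $A^0_\Gamma(k)$ is surjective over $\R$ and $ev$ is injective;
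\item {\em nondegenerate} if it is trivalent and $\det A_\Gamma(k)\neq0$.
\end{itemize}
\end{definition}

Nondegenerate types are regular, and regular types have $\dim Z_\Gamma=n$. In general or regular types no edge has slope zero. At each of their trivalent vertices $v$, either the slopes span a plane or they are $(m,-m,0)$ with $m\neq0$. In the first case let $\mu_v$ be the divisibility of the wedge product of two of the slopes, and put $F_v=\frac{2}{\mu_v}\sin\frac{\mu_v\lambda}{2}$. In the second case put $F_v=\lambda$.

\subsection{The correspondence formula}

The following is \cite[Theorem 1.1]{Parker} together with the correspondence and gluing formulas of \cite[Section 2]{Parker}.

\begin{theorem}[Parker]\label{thm:parker}
To each general type $\gamma$ with $n$ legs there is attached a series $F_\gamma\in\lambda^{n-2}\Q[[\lambda^2]]$ with the following properties.
\begin{enumerate}
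\item
For generic $a$,
$$\sum_gN_g\lambda^{2g-2+n}=\sum_\gamma\Big|\coker\Big(Z_{\gamma,\Z}\to\bigoplus_iM/M_i\Big)\Big|\,\frac{F_\gamma}{|\Aut\gamma|},$$
where $\gamma$ runs over general types containing a tropical curve with $\pi_ix_{v(i)}=a_i$.
\item
For generic $\delta\in M_\R^{E(\gamma)}$,
$$F_\gamma=\sum_{(\gamma_v)}|\coker D|\prod_{v\in V(\gamma)}\frac{F_{\gamma_v}}{|\Aut\gamma_v|}.$$
Here $\gamma_v$ is a general type whose legs are the half-edges at $v$, and
$$D:\Z^{E(\gamma)}\oplus\bigoplus_vZ_{\gamma_v,\Z}\to M^{E(\gamma)}$$
is given by $x_e-t_ek_e$. The sum is over those $(\gamma_v)$ for which $D=\delta$ has a solution consisting of real numbers $t_e$ and tropical curves of the types $\gamma_v$.
\item
If $\gamma$ is a single trivalent vertex $v$, then $F_\gamma=F_v$.
\end{enumerate}
\end{theorem}

\subsection{Gaussian resolution of superabundant curves}

We now solve this recursion by choosing $\delta$ at random.

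\begin{definition}\label{def:prob}
Let $(\Gamma,k)$ be regular, and let $E_0$ be the set of edges whose length does not vanish identically on $Z_\Gamma$. Let $t^{(0)}$ be the length vector of a point of $Z_\Gamma$, nonzero on every edge of $E_0$. Take independent standard Gaussian vectors $\xi_e\in M_\R$. Given $E_j$ and $t^{(j)}$, solve
$$
x_e-t_ek_e=\begin{cases}|t^{(j)}_e|^{1/2}\,\xi_e&\text{if }e\in E_j,\\ 0&\text{otherwise,}\end{cases}
$$
and call the resulting lengths $t^{(j+1)}$. They are uniquely determined outside $E_0$. Let $E_{j+1}$ be the set of edges outside $E_0\cup\dots\cup E_j$ on which $t^{(j+1)}\neq0$. The sets $E_j$ are almost surely constant.

We define $\Prob(\Gamma,k;t^{(0)})$ as the probability that the $E_j$ exhaust $E$ and that $t^{(j)}>0$ on $E_j$ for all $j\geq0$. If $(\Gamma,k)$ is nondegenerate and $a$ is generic, we take $t^{(0)}$ from the point $A_\Gamma(k)^{-1}(0,a)$ and write $\Prob(\Gamma,k)$.
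\end{definition}

\begin{prop}\label{prop:A_model}
In each genus only finitely many nondegenerate types have $\Prob(\Gamma,k)>0$, and their slopes lie in the span of the $m_i$. For generic $a$,
$$
\sum_gN_g\lambda^{2g-2+n}=\sum_{(\Gamma,k)\text{ nondegenerate}}\frac{\Prob(\Gamma,k)\,|\det A_\Gamma(k)|}{|\Aut(\Gamma,k)|}\prod_vF_v .
$$
\end{prop}

\begin{proof}
We suppress $k$ from the notation. For a regular type $\Gamma$, let $\bar\Gamma$ be obtained by contracting the edges outside $E_0$, so that $Z_{\bar\Gamma}=Z_\Gamma$.

Let $\gamma$ be general. We claim that a regular $\Gamma$ with an identification $\bar\Gamma=\gamma$ is the same as a collection of regular types $K_v$, one for each vertex of $\gamma$, for which the map $D$ on $\R^{E(\gamma)}\oplus\bigoplus Z_{K_v}$ is surjective. Indeed, $A^0_\Gamma$ is surjective if and only if $D$ and all the $A^0_{K_v}$ are. An element of $Z_{K_v}$ killed by $ev$ extends to an element of $Z_\Gamma$ killed by $ev$, by changing the lengths of the adjacent edges. So the clusters of a regular type are regular. Conversely, if $A^0_\Gamma$ is surjective, then $Z_\Gamma\supset Z_\gamma$ and both have dimension $n$, so they are equal. This proves the claim. In this situation
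\begin{equation}\label{eqn:index}
|\coker A^0_\Gamma|=|\coker D|\prod_v|\coker A^0_{K_v}| .
\end{equation}

As $\delta$ varies, the solutions of $D=\delta$ sweep out $\bigoplus Z_{K_v}$. Hence $E_1$ is the union of the edge sets of the $\bar K_v$. The later steps of Definition \ref{def:prob} for $\Gamma$ are the steps for the separate $K_v$, started from $t^{(1)}$.

In particular, a type with $\Prob>0$ is obtained from a tropical curve by repeatedly replacing vertices with tropical curves. The slopes of a tropical curve form its electrical flow, so they are linear combinations of its legs with coefficients in $[-1,1]$. This gives the first assertion, and shows that the sums below are finite in each order of $\lambda$.

Next we show that, for a tropical curve of general type $\gamma$ with lengths $t^{(0)}$,
\begin{equation}\label{eqn:unfold}
\frac{F_\gamma}{|\Aut\gamma|}=\sum_{\Gamma\text{ regular},\ \bar\Gamma\cong\gamma}\frac{\Prob(\Gamma;t^{(0)})\,|\coker A^0_\Gamma|}{|\Aut\Gamma|}\prod_{v\in V(\Gamma)}F_v .
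\end{equation}
If $\gamma$ has one vertex, then it has three legs and $E_0=\emptyset$. Only $\Gamma=\gamma$ contributes, and \eqref{eqn:unfold} is Theorem \ref{thm:parker}(3).

Otherwise we use induction on the order in $\lambda$. The product in Theorem \ref{thm:parker}(2) has at least two factors, each divisible by $\lambda$. Apply that formula with $\delta_e=(t^{(0)}_e)^{1/2}\xi_e$. A collection $(\gamma_v)$ contributes exactly when $D$ is surjective and $t^{(1)}>0$ on the edges of the $\gamma_v$. Substitute \eqref{eqn:unfold} for each $\gamma_v$ with lengths $t^{(1)}$, take the expectation over $\delta$, and use \eqref{eqn:index}. This gives \eqref{eqn:unfold} for $\gamma$.

Finally, insert \eqref{eqn:unfold} in Theorem \ref{thm:parker}(1). The product of the two lattice indices is $|\det A_\Gamma|$.
\end{proof}

\section{Kodaira-Spencer gravity on the mirror}\label{sec:KS}

\subsection{The Feynman rules}\label{sec:rules}

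A polyvector field on $\check X=N_\C/2\pi iN$ is a Fourier series with terms $\alpha\,e^{m\cdot z}\nu$. Here $\alpha$ is a differential form on $N_\R$, read as a $(0,*)$-form through $dx\mapsto\half d\bar z$, and $\nu\in\wedge^*N$ is a function of an odd vector $\psi\in M_\C$. On such a term $\pdb=d$ and $\partial_z=m+\half\partial_x$, and the BV operator is $\Delta=\partial_z\cdot\partial_\psi$. The trace $\Tr$ selects $m=0$ and integrates over $x$ and $\psi$.

The KS action on divergence-free fields is
$$\lambda^{-2}\Big(\half\Tr(\varphi\,\Delta^{-1}\pdb\varphi)+\tfrac16\Tr\varphi^3\Big).$$
Its equation of motion is the Maurer-Cartan equation $\pdb\varphi+\half\Delta(\varphi^2)=0$. Its vertex is the trace of a triple product, and its propagator is the kernel of $\Delta\int_0^\infty\pdb^*e^{-t\square}dt$ \cite{BCOV,CL}. We now write these rules out.

Let $\tau(\xi)=(2\pi)^{-d/2}e^{-|\xi|^2/2}d\xi^1\cdots d\xi^d$ be the Gaussian Thom form on $\R^d$. On $\C^3$, the heat kernel and its $\pdb^*$ are the two components of the form $e^{-z\cdot y}d^3y$, where $y=\bar z/2t$ and $d$ acts on $\bar z$ and $t$ \cite{BGKWY,Wang}. By Poisson summation, its periodization is
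$$\sum_{k\in M}\tau\Big(\frac{x-tk}{\sqrt t}\Big)\,e^{-k\cdot z}.$$
The polyvector part of the heat kernel is $\delta^3(\psi-\psi')$. Applying $\Delta$ turns it into $\int d\phi\,\delta^3(\psi-\psi'-\phi y)$, where $\phi$ is an odd scalar and $y=-\partial_z$. The polyvector $\nu_i$ is the delta function of $\pi_i\psi$. So the Berezin integral attached to a graph is the integral of the delta function of $A_\Gamma(y)(\psi,\phi)$, which is $\det A_\Gamma(y)$. The same linear map thus governs the forms and the polyvectors. This is the double copy structure of KS gravity; see \cite{BDH}.

We will need to vary the metric. Regard it as a positive symmetric map $G:M_\R\to N_\R$, and put
$$
T_e=t_eG,\qquad
\xi_e=T_e^{-1/2}(x_e-T_ek_e),\qquad
\xi_i=\hp^{1/2}\pi_iG^{-1}x_{v(i)}-\hp^{-1/2}a_i ,
$$
using fixed linear coordinates on $(M/M_i)_\R$. Let $\tau_e=\tau(\xi_e)$ and $\delta_i=\tau(\xi_i)$. Let $y_e=k_e-\half\partial_{x_e}$, where the derivative acts on $\tau_e$ only. When the metric is fixed we take $G=1$.

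\begin{definition}\label{def:feynman}
For a trivalent graph $\Gamma$, the {\em Feynman form} on $\R_{>0}^E$ is
\begin{equation}\label{eqn:feynman}
\omega_\Gamma=\sum_{\text{integral flows }k}\ \int_{x\in N_\R^V}\det A_\Gamma(y)\Big(\bigwedge_e\tau_e\wedge\bigwedge_i\delta_i\Big).
\end{equation}
\end{definition}

Orientations of the source and target of $A_\Gamma$ fix the sign of the determinant, the orientation of the domain and the order of the Thom forms. The integral of $\omega_\Gamma$ is independent of these choices. This convention also fixes the normalization of $\lambda^2$.

If $\bigcap M_i\neq0$, then $A_\Gamma$ kills a translation, and both sides of Theorems \ref{thm:main_intro} and \ref{thm:limit_intro} vanish. So we assume $\bigcap M_i=0$. Then \eqref{eqn:feynman} converges for each $t$, with Gaussian decay in $x$ and $k$.

A trivalent cluster $K$ of genus $g$ with $r$ legs has $3g-3+r$ edges. If $r<3$, the rows of $A_\Gamma$ belonging to $K$ are dependent and $\det A_\Gamma\equiv0$. If $r=3$, then $A^0_K(y)$ becomes square on setting $x_{v_0}=0$, and we call its determinant $D_K(y)$. By block triangularity,
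\begin{equation}\label{eqn:factor}
\det A_\Gamma(y)=D_K(y)\,\det A_{\Gamma/K}(y)
\end{equation}
for compatible orientations.

\begin{definition}
For a trivalent graph $K$ with three legs $m_1,m_2,m_3$, put
$$
\theta_K=\sum_k\int_{x_{v_0}=0}D_K(y)\bigwedge_e\tau_e,\qquad
\Ver(m_1,m_2,m_3)=\sum_K\frac{\lambda^{2g(K)}}{|\Aut K|}\int_{\R_{>0}^{E(K)}}\theta_K .
$$
The graph with one vertex contributes $1$.
\end{definition}

In Sections \ref{sec:short} and \ref{sec:long} the lattice $M$ may have any rank $d$. We also allow $G$ and $a$ to depend affinely on a parameter $\sigma\in[0,1]$. Then $G$ is diagonal in suitable fixed real coordinates, and all differentials include $d\sigma$.

\subsection{Short edges}\label{sec:short}

The sum over momenta is not absolutely integrable near $t=0$, so we resum it. Let $K$ be a graph of genus $g$ whose legs at the vertex $v$ have total momentum $\ell_v$. Let $k^*$ be the electrical flow and $k^0$ any integral flow. Let $\Omega$ be the form $(u,u')=\sum u_e\cdot T_eu'_e$ on $H_1(K,M_\R)$. For a winding $w\in H^1(K,N)$, put $J=\Omega^{-1}w$ and
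\begin{gather*}
\varepsilon_w=\exp\big(-2\pi^2\langle w,J\rangle+2\pi i\langle w,k^*-k^0\rangle\big),\\
p_e=\sum_vc_{ev}Y_v+\pi iJ_e,\qquad Y_v=\ell_v+\half\partial_{x_v}.
\end{gather*}
Let $[dp]$ be the product of the $dp_a^j$, where $a$ runs over the edges outside a spanning tree, $j$ runs over lattice coordinates, and $d$ acts on $c$ and $J$. It has degree $dg$. Finally, for independent standard Gaussian vectors $\zeta_e$, put
$$X_v=\sum_ec_{ev}\big(T_ek^*_e+T_e^{1/2}\zeta_e\big).$$

\begin{lemma}\label{lem:cluster}
Let $f$ be a polynomial, and let $\Phi$ be a form in the $x_v$ all of whose derivatives are bounded. Then
\begin{equation}\label{eqn:cluster}
\sum_k\int_{x_v,\ v\neq v_0}\Big(f(y)\bigwedge_e\tau_e\Big)\wedge\Phi=\pm\sum_w\varepsilon_w\,f(p)\,[dp]\wedge\mathbb{E}_\zeta\,\Phi^\sharp ,
\end{equation}
where $\Phi^\sharp$ is obtained by the substitutions
$$x_v=x_{v_0}+X_v,\qquad dx_v=dx_{v_0}+\sum_ec_{ev}\,dT_e\,p_e .$$
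The operators $Y_v$ act on $\Phi$ before the substitution, and the sign depends only on orientations.
\end{lemma}

\begin{proof}
By Fourier inversion and approximation, we may take $\Phi=\exp\sum_v(i\kappa_v\cdot x_v+\eta_v\cdot dx_v)$ with $\eta_v$ odd. We have
$$
\tau_e=\int\exp\big(i\kappa_e\cdot(x_e-T_ey_e)+\eta_e\cdot(dx_e-dT_e\,y_e)\big)\,\frac{d\eta_e\,d\kappa_e}{(2\pi)^d},
$$
and in this integral the operator $y_e$ is multiplication by $k_e-\frac i2\kappa_e$.

Integration over the $x_v$ forces $(\kappa_e)$ and $(\eta_e)$ to be flows with legs $-\kappa_v$ and $-\eta_v$ at the vertices $v\neq v_0$. Write each of $k,\kappa,\eta,y$ as its electrical part, marked by a star, plus a cycle, marked by a prime. The two parts are orthogonal for $(\cdot,\cdot)$.

Apply Poisson summation in $k$. For a polynomial $F$,
$$
\iint F(y')\,e^{-i(\kappa',y')+2\pi i\langle w,k'\rangle}\,\frac{d\kappa'\,dk'}{(2\pi)^{dg}}
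=\frac{e^{-2\pi^2\langle w,J\rangle}}{\det\Omega}\,F(\pi iJ),
$$
as one checks on exponential $F$ by completing the square, first in $\kappa'$ and then in $k'$. So $y$ is replaced by $p$.

The integral over $\eta'$ gives the product of the components of $\sum_e\gamma_{ae}\,dT_e\,p_e$, where $\gamma_a$ is the fundamental cycle of the edge $a$. Since $\sum_e\gamma_{ae}T_ep_e=\pi i\,w(\gamma_a)$ is constant, this product is $\pm\det\Omega\,[dp]$. Two factors remain. The factor $e^{-i(\kappa^*,y^*)}$ equals $\mathbb{E}\exp(i\sum\kappa_v\cdot X_v)$, and $\exp(-\sum\eta^*_e\cdot dT_e\,p_e)$ performs the substitution for $dx_v$.
\end{proof}

As in \cite{Wang}, we compactify the region of small heat times. Order a set of edges so that $t_1\leq\dots\leq t_r$. On this sector we use the coordinates
$$\rho_j=(t_j/t_{j+1})^{1/2}\quad(j<r),\qquad\rho_r=t_r^{1/2},$$
and we add the faces $\rho_j=0$. The same coordinates serve for several clusters at once.

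\begin{lemma}\label{lem:hepp}
Assume that the $t_e$ are bounded.
\begin{enumerate}
\item
The functions $c_{ev}$ and $X_v$, and the products of $\varepsilon_w$ with polynomials in $J$ and its derivatives, are smooth in $(\rho,\sigma)$. The sum over $w$ converges with all derivatives, with bounds polynomial in the $\ell_v$.
\item
Let $S=\{1,\dots,i\}$. On the face $\rho_i=0$, only those $w$ which vanish on the cycles of $S$ contribute. There the right side of \eqref{eqn:cluster} depends on $\rho_1,\dots,\rho_{i-1}$ only through the $p_e$ with $e\in S$ occurring in $f(p)[dp]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the minimal spanning tree, so that $a$ is the longest edge of $\gamma_a$. Let $\Omega_{ab}=\sum_e\gamma_{ae}\gamma_{be}t_e$ and $H=\operatorname{diag}(t_a)$. Then $H\leq(\Omega_{ab})\leq CH$, and $H^{-1}(\Omega_{ab})$ is a polynomial matrix in $\rho$ with determinant at least $1$. Its inverse is therefore smooth.

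To obtain $c$, correct a flow on the tree by a cycle, using this inverse. The correction involves only the ratios $t_e/t_a$ with $e\in\gamma_a$, so $c$ is smooth. Likewise $J$ is a smooth matrix applied to $(w(\gamma_a)/t_a)_a$, and $\langle w,J\rangle$ is comparable to $\sum_a|w(\gamma_a)|^2/t_a$. Every derivative of $J$ is thus bounded by a power of $\langle w,J\rangle$. This proves (1) and the first claim of (2).

At $\rho_i=0$, the rows of $H^{-1}(\Omega_{ab})$ with $a\notin S$ involve only edges outside $S$, and vanish in the columns $b\in S$. So $c_{ev}$ and $J_e$ for $e\notin S$ are those of $K/S$. Since $T_e=0$ on the face for $e\in S$, the second claim follows.
\end{proof}

\subsection{Long edges}\label{sec:long}

For large $t$ the integrand concentrates on thin tubes, and pointwise bounds are not sufficient. We count preimages instead, in the spirit of the semialgebraic forms of \cite{KS2}.

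\begin{definition}
A form $\alpha$ on a semialgebraic domain is {\em tame of size at most $C$}, written $\|\alpha\|\leq C$, if it is a sum or integral of terms $h\,d\phi_1\wedge\dots\wedge d\phi_q$, where
\begin{itemize}
\item the sum or integral of $\sup|h|$ is at most $C$;
\item the $\phi_j$ are semialgebraic functions with values in $[-1,1]$, of complexity bounded in terms of the graph.
\end{itemize}
\end{definition}

Sizes are submultiplicative under the wedge product. A semialgebraic map of bounded complexity has boundedly many nondegenerate preimages of any point. So, by the area formula, a tame form of top degree satisfies $\int|\alpha|\leq C'\|\alpha\|$.

Let $\Gamma$ be any graph and $f$ any polynomial. Consider the integrand of \eqref{eqn:feynman} with $f$ in place of $\det A_\Gamma$, or its variant in which the $\delta_i$ are omitted and $x_{v_0}=0$. For $S\subset E$ and $C,L\geq1$, let
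$$U(S,C,L)=\{t_e\leq C\text{ for }e\in S,\quad t_e\geq L\text{ for }e\notin S\}.$$
On this region we apply Lemma \ref{lem:cluster} to every cluster of $S$. The result is a sum $\sum_k\alpha_k$ over integral flows $k$ on $\Gamma/S$, where $\alpha_k$ is a form in $t$, $\sigma$ and the positions of the clusters.

We define its {\em leading term} $\alpha^0_k$ as follows. Set $y_e=k_e$ in $f$ for $e\notin S$, evaluate each cluster with $\Phi=1$, and multiply by the Thom forms $\tau_e$ and $\delta_i$ of the graph $\Gamma/S$. The cluster factor has degree $d\cdot g(S)$, and the other factor does not depend on $t_S=(t_e)_{e\in S}$.

\begin{prop}\label{prop:long}
Fix $C$. The following hold on $U(S,C,L)$, uniformly for $L\geq1$ and $\hp\leq1$.
\begin{enumerate}
\item
The sum $\sum_k\|\alpha_k\|$ is bounded. It is $O(\hp^{1/2})$ if some $\delta_i$ is replaced by one of its $x$-derivatives.
\item
The flows with $|k_e|>\sum|m_i|$ for some $e\notin S$ contribute $O(e^{-cL})$ to this sum, for some $c>0$.
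\item
For each $k$, we have $\|\alpha_k-\alpha_k^0\|=O(L^{-1/2}+\hp^{1/2})$. The term $\hp^{1/2}$ is absent in the variant without $\delta_i$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in one sector of the variables $t_S$. Let $\tilde x_v$ be the position of the cluster of $v$ plus $X_v$. Let $\tilde\xi$ be the collection of the $\xi_e$ for $e\notin S$ and the $\xi_i$, evaluated at $\tilde x$. Put $u_e=t_e^{-1/2}\leq L^{-1/2}$ for $e\notin S$.

An $x$-derivative of $\xi_e$ is a multiple of $u_e$. An $x$-derivative of $d\xi_e$ is a combination of $du_e$ and $u_e\,d\sigma$. By Lemma \ref{lem:hepp}, the substitution $\sharp$ turns $d\xi_e$ into $d\tilde\xi_e$ plus $u_e$ times a form in $(\rho,\sigma)$, whose coefficients are controlled after multiplication by $\varepsilon_w$. The same holds for $\xi_i$, with the constant $\hp^{1/2}$ in place of $u_e$.

Thus $\alpha_k$ is the expectation over $\zeta$ of a finite sum of terms
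\begin{equation}\label{eqn:terms}
h\,e^{-|\tilde\xi|^2/2}\times\big(\text{a product of some of the }d\tilde\xi,\ du_e,\ d\rho_j,\ d\sigma\big),
\end{equation}
where $h$ is bounded by a polynomial in $(k,\zeta,\tilde\xi)$. Each derivative or correction contributes a factor $u_e$, $du_e$ or $\hp^{1/2}$. For fixed $\zeta$ these terms are tame, because a polynomial times $e^{-s^2/4}ds$ is a bounded multiple of $d(s/\sqrt{1+s^2})$.

To sum over $k$, extend $k$ to a real flow $\hat k$ on $\Gamma$ by using the electrical flow in each cluster. Let $k^\Gamma$ be the electrical flow of the whole graph. On every edge,
$$\tilde x_e=T_e\hat k_e+T_e^{1/2}b_e .$$
Here $b_e=\tilde\xi_e$ for $e\notin S$, and $(b_e)_{e\in S}$ is an orthogonal projection of $\zeta$. The cycle $\hat k-k^\Gamma$ pairs to zero with $(\tilde x_e)$ and with $(T_ek^\Gamma_e)$. By the Cauchy-Schwarz inequality,
$$
(\hat k-k^\Gamma,\hat k-k^\Gamma)\leq|\tilde\xi|^2+|\zeta|^2 .
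$$
The left side is at least $cL\sum_{e\notin S}|k_e-k^\Gamma_e|^2$, and $|k_e^\Gamma|\leq\sum|m_i|$. Using half of the Gaussian factor in $(\tilde\xi,\zeta)$ for this estimate gives (1) and (2).

For (3), discard the terms with a factor $u_e$, $du_e$ or $\hp^{1/2}$. What remains is $\alpha_k^0$ with $\tilde\xi$ in place of $\xi$, averaged over $\zeta$. Replace $X$ by $sX$ for $0\leq s\leq1$. The derivative in $s$ is again a sum of terms \eqref{eqn:terms}, each with a factor $u_e$, $du_e$ or $\hp^{1/2}$. Integrating over $s$ finishes the proof.
\end{proof}

The regions $U(S,1,1)$ cover $\R_{>0}^E$, so we obtain:

\begin{corollary}\label{cor:finite}
The forms $\omega_\Gamma$ and $\theta_K$ are absolutely integrable, and $\int|\omega_\Gamma|$ is bounded for $\hp\leq1$.
\end{corollary}

We will pass to limits by means of the following lemma. Let $\chi_L:[0,\infty]\to[0,1]$ be continuous, equal to $0$ on $[0,L]$ and to $1$ on $[2L,\infty]$.

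\begin{lemma}\label{lem:localize}
Let $\omega_j$ be measures on $\R_{>0}^E$ of bounded total variation. Suppose that for each $S\subset E$ there is a finite measure $\omega^S$ on $[0,\infty)^S$ such that
$$
\lim_{L\to\infty}\limsup_{j\to\infty}\Big|\int\phi(t_S)\prod_{e\notin S}\chi_L(t_e)\,\omega_j-\int\phi\,\omega^S\Big|=0
$$
for all $\phi\in C_c([0,\infty)^S)$. Then $\int\omega_j\to\sum_S\int\omega^S$.
\end{lemma}

\begin{proof}
Consider any weak limit of a subsequence on the compact space $[0,\infty]^E$. By dominated convergence, its restriction to the stratum where exactly the coordinates in $S$ are finite is $\omega^S$. So all such limits have the stated total mass.
\end{proof}

\subsection{Cancellation of the anomaly}\label{sec:anomaly}

We return to rank three. Let $K$ be a trivalent graph of genus $g$ with four legs. For $p\in M_\C^{E(K)}$, the source of $A^0_K(p)$ has dimension four more than its target. Its maximal minors form a $4$-vector, which spans $\wedge^4\ker A^0_K(p)$ if $A^0_K(p)$ is surjective and is zero otherwise. Let
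$$Q_K(p)\in\wedge^4(M_\C^{\oplus4})$$
be the image of this $4$-vector under the map recording the positions of the four legs.

For $y_1,\dots,y_4\in M_\C$ with sum zero, let $p(t)$ be the electrical flow with these legs. It is invariant under scaling of $t$. Define
$$
\mathcal{A}_g(y)=\sum_K\frac1{|\Aut K|}\int_{\R_{>0}^{E(K)}/\R_{>0}}Q_K(p)\,[dp].
$$
The domain has dimension $3g$, and the integral converges by Lemma \ref{lem:hepp}. As in Section \ref{sec:rules}, the orientations enter twice and cancel. So $\mathcal{A}_g$ is a polynomial map which is equivariant under $SL(M_\C)$ and under permutations of the legs.

\begin{lemma}\label{lem:anomaly}
Let $U=\bigoplus_{i=1}^4M_\C/\C y_i$. For every $g\geq0$, the image of $\mathcal{A}_g(y)$ in $\wedge^4U$ is zero.
\end{lemma}

\begin{proof}
Let $\mathrm{vol}$ be the volume element of the diagonal $M_\C\subset M_\C^{\oplus4}$.

For $g=0$ there are three trees. Their $4$-vectors are $\mathrm{vol}\wedge u_{ij}$ for $1\leq i<j\leq3$, where $u_{ij}$ has the entry $y_i+y_j$ in the places $i,j$ and zero elsewhere. We have
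$$u_{12}+u_{13}+u_{23}=(y_1,y_2,y_3,y_4)-(y_4,y_4,y_4,y_4).$$
The first term vanishes in $U$ and the second is diagonal. This proves the lemma for $g=0$.

Let $g\geq1$. If the $y_i$ lie in a plane, then so does $p$, and $[dp]=0$. So assume that $y_1,y_2,y_3$ form a basis. Consider the complex
$$
M_\C\longrightarrow U\longrightarrow\wedge^2M_\C ,
$$
where the first map is the diagonal and the second sends $(x_i)$ to $\sum y_i\wedge x_i$. The first map is injective and the second is surjective. Let $H$ be the middle cohomology.

For $(x,t)\in\ker A^0_K(p)$, the flow condition gives $\sum_iy_i\wedge x_{v(i)}=\sum_ep_e\wedge x_e=0$. This kernel also contains the translations. Hence the image of $Q_K(p)$ in $\wedge^4U$ lies in the subspace $\mathrm{vol}\wedge H\cong H$, which is independent of $K$ and $t$. The same is then true of $\mathcal{A}_g(y)$.

There is an element of $SL(M_\C)$ which permutes $y_1,y_2,y_3$ cyclically. Combined with the inverse permutation of the legs, it generates a group $\Z/3$ which fixes $y$, and therefore fixes $\mathcal{A}_g(y)$. The invariants of this group in $M_\C$, $U$ and $\wedge^2M_\C$ have dimensions $1$, $2$ and $1$. So $H$ has no nonzero invariants, and the lemma follows.
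\end{proof}

\section{Proof of Theorem \ref{thm:main_intro} by asymptotic analysis}\label{sec:proof}

\subsection{The tropical limit}

We first treat graphs in which every edge is long.

\begin{lemma}\label{lem:gaussian}
Let $(\Gamma,k)$ be nondegenerate and let $a$ be generic. Then
$$
\lim_{L\to\infty}\limsup_{\hp\to0}\Big|\int\prod_e\chi_L(t_e)\bigwedge_e\tau_e\wedge\bigwedge_i\delta_i-\operatorname{sign}(\det A_\Gamma(k))\,\Prob(\Gamma,k)\Big|=0 .
$$
\end{lemma}

\begin{proof}
Write $A=A_\Gamma(k)$. The integral is the expectation, over a standard Gaussian $\xi$, of the number of solutions of
$$
A(x,t)=\big((t_e^{1/2}\xi_e)_e,\ (\hp^{-1}a_i+\hp^{-1/2}\xi_i)_i\big),
$$
each counted with the sign of its Jacobian and the weight $\prod\chi_L(t_e)$. This count is uniformly bounded. So we may restrict to $|\xi|\leq R$, and take $L$ large in terms of $R$.

The Jacobian is a positive multiple of the determinant of $A_\Gamma$ at the slopes $k_e+\xi_e/2\sqrt{t_e}$, so it has the sign of $\det A$. Replace $t_e^{1/2}$ by $\max(t_e,L)^{1/2}$ in the equation. Applying $A^{-1}$ then gives a fixed point equation for a contraction in $t$. Let $t(\hp)$ be its unique solution. The count is $\operatorname{sign}(\det A)\prod\chi_L(t_e(\hp))$.

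Write $E_{\leq j}=E_0\cup\dots\cup E_j$. By the definition of these sets, the row of $A^{-1}$ giving $t_e$ vanishes on the components indexed by legs if $e\notin E_0$. It also vanishes on the components indexed by $E_{\leq j}$ if $e\notin E_{\leq j+1}$.

We have $t(\hp)=\hp^{-1}t^{(0)}+O(\hp^{-1/2})$. Put $\Lambda_j=\hp^{-1/2^j}$. By induction on $j$, as long as $t^{(i)}>0$ on $E_i$ for all $i<j$, we get
$$
t_e(\hp)=\Lambda_j\big(t^{(j)}_e+o(1)\big)\quad(e\in E_j),\qquad
t_e(\hp)=O(\Lambda_{j+1})\quad(e\notin E_{\leq j}).
$$
For almost every $\xi$, one of three cases occurs.
\begin{itemize}
\item
Some $t_e^{(j)}$ with $e\in E_j$ is negative. For the first such $j$ we have $t_e(\hp)\to-\infty$.
\item
The $E_j$ do not exhaust $E$. The remaining lengths then satisfy $\max|t_e|\leq CR\max(\max|t_e|,L)^{1/2}$, so they are smaller than $L$.
\item
Otherwise all $t_e(\hp)\to+\infty$.
\end{itemize}
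So $\prod\chi_L(t_e(\hp))$ tends to the indicator function of the event in Definition \ref{def:prob}, and dominated convergence applies.
\end{proof}

\begin{theorem}\label{thm:limit}
For generic $a$,
$$
\lim_{\hp\to0}\sum_g\KS_g(\hp)\lambda^{2g-2+n}
=\sum_{(\Gamma,k)\text{ nondegenerate}}\frac{\Prob(\Gamma,k)\,|\det A_\Gamma(k)|}{|\Aut(\Gamma,k)|}\prod_v\lambda\Ver_v .
$$
\end{theorem}

\begin{proof}
Fix a trivalent $\Gamma$ with $\det A_\Gamma\not\equiv0$, so that every cluster has at least three legs. We apply Lemma \ref{lem:localize} to $\omega_\Gamma$. For each $S$, Proposition \ref{prop:long} allows us to keep only finitely many $k$, and to replace $\alpha_k$ by $\alpha^0_k$.

The form $\alpha_k^0$ has degree $3g(S)$ in $t_S$. So it contributes only if $|S|=3g(S)$, that is, if every cluster has exactly three legs. In that case $\Gamma/S$ is trivalent, and by \eqref{eqn:factor}
$$
\alpha_k^0=\det A_{\Gamma/S}(k)\,\bigwedge_K\theta_K\wedge\bigwedge_{e\notin S}\tau_e\wedge\bigwedge_i\delta_i ,
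$$
where $K$ runs over the clusters. Lemma \ref{lem:gaussian} now gives
$$
\lim_{\hp\to0}\int\omega_\Gamma=\sum_{S,k}\Prob(\Gamma/S,k)\,|\det A_{\Gamma/S}(k)|\prod_K\int\theta_K ,
$$
summed over such $S$ and over nondegenerate $(\Gamma/S,k)$. A pair $(\Gamma,S)$ is the same as a trivalent graph with a three-legged graph inserted at each vertex. Summing over $\Gamma$ with the weights $1/|\Aut\Gamma|$ proves the theorem.
\end{proof}

\subsection{Independence of the metric and of the constraints}

\begin{prop}\label{prop:invariance}
The limit of $\KS_g(\hp)$ as $\hp\to0$ exists for all $G$ and $a$, and is independent of both.
\end{prop}

\begin{proof}
By Theorem \ref{thm:limit}, it suffices to show that the difference of the amplitudes for two choices of $(G,a)$ tends to zero. Join them by a segment with parameter $\sigma$. The forms $\tau_e$ and $\delta_i$ are closed, and the operators $y_e$ commute with $d$. So $\omega_\Gamma$ is a closed form of degree $|E|$ on $\R_{>0}^E\times[0,1]$. By Lemmas \ref{lem:cluster} and \ref{lem:hepp}, it extends smoothly to each compactified sector.

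Let $\chi=\chi_0(\sum t_e/\Lambda)$, where $\chi_0$ is a $C^1$ semialgebraic function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose $\Lambda\geq\hp^{-2}$ so large that inserting $\chi$ changes the integrals at $\sigma=0,1$ by at most $\hp$. Apply Stokes' theorem to $\chi\omega_\Gamma$. The walls between sectors cancel. So the difference of the two amplitudes is given by the faces $\rho_i=0$ and by the integrals of $d\chi\wedge\omega_\Gamma$.

\smallskip
{\em The faces.} For each nonempty $S\subset E$, the faces on which the edges of $S$ shrink at a common rate fit together into
$$(\R_{>0}^S/\R_{>0})\times\R_{>0}^{E\setminus S}\times[0,1].$$
Apply Lemma \ref{lem:cluster} to the clusters of $S$. On this face we have $w=0$, $X=0$, and $dT_e=0$ for $e\in S$. A cluster $K$ with at least one edge therefore contributes a form of degree $3g(K)$, pulled back from $\R_{>0}^{E(K)}/\R_{>0}$. Comparing dimensions, the integral vanishes unless there is exactly one such cluster and $|E(K)|=3g(K)+1$. This means that $K$ has four legs.

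Sum over all $K$ of a given genus $g'$ with $\Gamma/K$ fixed. We obtain a Feynman integral on $\Gamma/K$ in which the four-valent vertex carries $\mathcal{A}_{g'}(y_1,\dots,y_4)$. Here $y_j$ is the operator $\pm y_e$ of an adjacent edge, or the operator $m_i+\half\partial_x$ acting on an adjacent $\delta_i$. The sum of the $y_j$ is a total derivative in the position of the vertex, so we may set it to zero.

The polynomial weight of this graph is the pairing of $\mathcal{A}_{g'}$ with the polyvector parts of the remaining edges and inputs. The polyvector part of an edge $e$ is invariant under translating either end along $y_e$, and $\nu_i$ is invariant under translation along $m_i$. So if we replace $m_i+\half\partial_x$ by $m_i$, the pairing factors through $\wedge^4U$, and it vanishes by Lemma \ref{lem:anomaly}. Every remaining term contains a derivative of some $\delta_i$. By Proposition \ref{prop:long}(1), the faces contribute $O(\hp^{1/2})$ in total.

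\smallskip
{\em The term $d\chi\wedge\omega_\Gamma$.} The form $d\chi$ is tame of bounded size. So these measures, pushed forward to $\R_{>0}^E$, have bounded total variation. We check that Lemma \ref{lem:localize} applies with all $\omega^S=0$.

On $U(S,C,L)$, the part of $d\chi$ involving $dt_S$ has size $O(\Lambda^{-1})$. As in the proof of Theorem \ref{thm:limit}, we need only consider finitely many $\alpha^0_k$, for which all clusters have three legs and $(\Gamma/S,k)$ is nondegenerate. Inverting $A_{\Gamma/S}(k)$, we see that the vector $t'$ of lengths outside $S$ satisfies
$$|t'|\leq C'\big(|t'|^{1/2}|\xi|+\hp^{-1}+\hp^{-1/2}|\xi|\big).$$
On the support of $d\chi$ we have $\sum t_e\geq\Lambda\geq\hp^{-2}$, which forces $|\xi|\geq c\Lambda^{1/2}$ for small $\hp$. The Gaussian factor then makes the size of $d\chi\wedge\alpha_k^0$ tend to zero.
\end{proof}

\subsection{The three-point function}

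Let $(m_1,m_2,m_3)$ either span a plane or be of the form $(m,-m,0)$ with $m\neq0$. We can choose sublattices $M_i$ for which the graph with one vertex is nondegenerate. Every other nondegenerate type with three legs has $E_0=\emptyset$, and hence $\Prob=0$. By Theorem \ref{thm:limit} and Proposition \ref{prop:invariance}, the series $\Ver(m_1,m_2,m_3)$ is independent of the metric.

Choose a basis of $M$ in which all $m_i$ lie in $\Z^2\times0$, and regard $m_1\wedge m_2$ as an integer.

\begin{lemma}\label{lem:homogeneous}
There are constants $c_g$, independent of the $m_i$, such that
$$\Ver(m_1,m_2,m_3)=\sum_gc_g\lambda^{2g}(m_1\wedge m_2)^{2g}.$$
Moreover $c_0=1$ and $c_1=-1/24$.
\end{lemma}

\begin{proof}
We take $G=\operatorname{diag}(r,r,1)$ and let $r\to0$. Fix a graph $K$ of genus $g$ with $D_K\not\equiv0$. Expand $D_K(y)$ as a sum of products $f_1(y^1)f_2(y^2)f_3(y^3)$. Then $\theta_K$ is a sum of products of three forms of rank one. The two {\em horizontal} factors have heat times $rt$. The {\em vertical} factor has heat times $t$, and the momenta on its legs are zero.

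Subdivide $\R_{>0}^E$ according to which $t_e$ and which $rt_e$ are at most $1$, and apply Proposition \ref{prop:long}(1) to each factor. This shows that $\int|\theta_K|$ is bounded independently of $r$. We now compute the measures $\omega^S$ of Lemma \ref{lem:localize}.

\smallskip
{\em The case $S\neq E$.} We work on $U(S,C,L)$ with $L>C$ and $r$ small. By Proposition \ref{prop:long}(2) and (3), up to an error of size $O(L^{-1/2})$, the vertical factor equals its leading term with $k=0$. In that term $y^3_e=0$ for all $e\notin S$, and exactly $g(S)$ differentials involve $t_S$.

For a horizontal factor, use the expression \eqref{eqn:terms} for the set $\{e:rt_e\leq1\}$, which contains $S$. In every sector the first $i=|S|$ edges are those of $S$. If $S\neq\emptyset$, then $\rho_i=O(L^{-1/2}+r^{1/2})$. Replace $\rho_i$ by $s\rho_i$ and differentiate in $s\in[0,1]$. By Lemma \ref{lem:hepp}(1), this gives terms \eqref{eqn:terms} with a factor $\rho_i$ or $d\rho_i$, which are summable over $k$ as before. So setting $\rho_i=0$ changes the factor by a form of size $O(L^{-1/2}+r^{1/2})$. By Lemma \ref{lem:hepp}(2), after this change at most $g(S)$ differentials involve $t_S$.

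The product of the three factors can therefore have top degree only if $|S|\leq3g(S)$. Then every cluster of $S$ has three legs, and $D_K$ is divisible by $D_{K/S}$. The graph $K/S$ is trivalent with three legs and at least one edge, so it contains a cycle. Its determinant vanishes when $y^3_e=0$ on all its edges, because the vertical equations around that cycle are dependent. Hence $\omega^S=0$.

\smallskip
{\em The case $S=E$.} For bounded $t$, the nonzero windings in the horizontal factors contribute $O(e^{-c/r})$. So these factors converge to $f_j(p^j)[dp^j]$, where $p^j$ is the $j$-th coordinate of the electrical flow. The limit $\omega^E$ is thus polynomial in $m_1,m_2\in\R^2$, and it has finite total variation by the uniform bound.

Under $h\in GL_2(\R)$, each of $D_K$ and $[dp^1]\wedge[dp^2]$ is multiplied by $(\det h)^g$. So $\omega^E$ is $(m_1\wedge m_2)^{2g}$ times its value on the standard basis. This proves the first assertion.

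\smallskip
{\em One loop.} The only graph of genus one with $D_K\not\equiv0$ is the triangle, and it has no automorphisms. Put $s=t_1+t_2+t_3$ and $\mu=m_1\wedge m_2$. For the vertical winding $w\in\Z$ we have $p^3=\pi iw/s$ and $D_K(p)=\pm\mu p^3$.

With our orientations, $\bigwedge_e(dx_e-dT_e\,y_e)$ is $\det G\cdot D_K(y)$ times the volume element in $(x,t)$. Also $\det\Omega=s^3\det G$. The Gaussian integral in the proof of Lemma \ref{lem:cluster} then gives
$$
\omega^E=\sum_{w\in\Z}e^{-2\pi^2w^2/s}\,D_K(p)^2\,\frac{dt_1dt_2dt_3}{s^3}.
$$
Lebesgue measure on $\R_{>0}^3$ pushes forward to $\half s^2ds$, so
$$
c_1=-\frac12\sum_{w\neq0}\pi^2w^2\int_0^\infty e^{-2\pi^2w^2/s}\,\frac{ds}{s^3}
=-\sum_{w\neq0}\frac1{8\pi^2w^2}=-\frac1{24}.\qedhere
$$
\end{proof}

The last step uses a relation among four coplanar legs. The same relation appears in the A-model in \cite[Section 3]{Parker}.

\begin{theorem}\label{thm:vertex}
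We have $\lambda\Ver_v=F_v$ for every vertex $v$ whose slopes span a plane or are of the form $(m,-m,0)$ with $m\neq0$.
\end{theorem}

\begin{proof}
Put $F(u)=\sum_gc_g\lambda^{2g}u^{2g+1}$. Take pairwise independent $m_1,\dots,m_4\in\Z^2\times0$ with sum zero. Let $M_1,M_2,M_3$ be the saturations of $\langle m_1\rangle$, $\langle m_2,e_3\rangle$, $\langle m_3,e_3\rangle$, and let $M_4=M$.

By Proposition \ref{prop:A_model}, a nondegenerate type with $\Prob>0$ has horizontal slopes. It therefore has no cycle, and is one of the three trees $(ij|kl)$. Up to a factor common to the three trees, $|\det A|$ is the absolute value of $(m_i\wedge m_j)(m_k\wedge m_l)$. The length of the edge is a nonzero linear function of $a$. So each tree contributes for exactly one of the constraints $a$ and $-a$.

By Proposition \ref{prop:invariance}, the two totals agree. Put $\alpha=m_2\wedge m_3$, $\beta=m_3\wedge m_1$ and $\gamma=m_1\wedge m_2$. Theorem \ref{thm:limit} and Lemma \ref{lem:homogeneous} give
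$$
\pm F(\alpha)F(\beta-\gamma)\pm F(\beta)F(\gamma-\alpha)\pm F(\gamma)F(\alpha-\beta)=0 .
$$
At $\lambda=0$ the three products are nonzero and have sum zero, so the three signs are equal. The triples $(\alpha,\beta,\gamma)$ which occur are Zariski dense. Hence the relation holds identically in each order of $\lambda$.

Differentiating twice in $\gamma$ at $\gamma=0$ gives $F(\alpha)F''(\beta)=F''(\alpha)F(\beta)$. Differentiating this in $\beta$ at $\beta=0$ gives
$$F''=6c_1\lambda^2F=-\tfrac14\lambda^2F .$$
Therefore $F(u)=\frac2\lambda\sin\frac{\lambda u}2$, which is the assertion.
\end{proof}

\begin{theorem}\label{thm:main}
Every $\omega_\Gamma$ is absolutely integrable, and $\lim_{\hp\to0}\KS_g(\hp)=N_g$ for all $g$, $G$ and $a$.
\end{theorem}

\begin{proof}
The first statement is Corollary \ref{cor:finite}. By Proposition \ref{prop:invariance}, we may assume that $a$ is generic. Substituting Theorem \ref{thm:vertex} in Theorem \ref{thm:limit} gives the right side of Proposition \ref{prop:A_model}.
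\end{proof}

\begin{example}
Following \cite[Section 3]{Parker}, take
$$m_1=(1,0,0),\quad m_2=(-1,0,2),\quad m_3=(0,1,0),\quad m_4=(0,-1,-2).$$
There is a superabundant general type $\gamma$ with two vertices, carrying the legs $1,2$ and $3,4$, which are joined by two edges $e,e'$ of slope $(0,0,1)$. Choose constraints which are met by a curve of this type.

Its resolutions are two squares, with the legs in the cyclic orders $(1234)$ and $(1243)$. In each of them $E_0=\{e,e'\}$. The two other edges have lengths of order $\hp^{-1/2}$, proportional to the first two coordinates of $\xi_e-\xi_{e'}$. So the two probabilities are the Gaussian measures of adjacent quadrants, namely $\vartheta/2\pi$ and $(\pi-\vartheta)/2\pi$ for an angle $\vartheta$ determined by the metric.

The limits of the two one-loop Feynman integrals thus depend on the metric and are in general irrational. The probabilities add up to $\frac12=1/|\Aut\gamma|$, which is the weight of $\gamma$ in the A-model.
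\end{example}

\end{document}
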